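# Failure of the energy balance for the 3D Navier–Stokes equations with smooth forcing, up to the Lions exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray–Hopf solutions of the 3D Navier–Stokes equations (NSEs) with dissipation $(-\Delta)^\gamma$ satisfy the energy equality if $\gamma\ge\frac54$. We show that this fails for every $1\le\gamma<\frac54$, in particular for the classical NSEs, even for smooth data and an arbitrarily small smooth force. The solution is smooth up to a finite time, at which all but an arbitrarily small fraction of its kinetic energy concentrates at a point and disappears.

## 1. Introduction

We study the equations

$$\partial_tu+(u\cdot\nabla)u+\nabla p+(-\Delta)^\gamma u=f,\qquad \nabla\cdot u=0,\qquad u(0)=u_0\quad\text{on }\mathbb R^3.\tag{1.1}$$

The case $\gamma=1$ gives the NSEs, and $\gamma>1$ their hyperviscous version. Smooth solutions obey the energy balance

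$$\tfrac12\|u(t)\|_{L^2}^2+\int_0^t\|(-\Delta)^{\gamma/2}u\|_{L^2}^2\,ds=\tfrac12\|u_0\|_{L^2}^2+\int_0^t\!\!\int f\cdot u\,dx\,ds.\tag{1.2}$$

For $\gamma\ge\frac54$, J.-L. Lions [Li69] deduced global regularity from (1.2). For $\gamma<\frac54$ the energy is supercritical, and Leray's construction gives (1.2) only as an inequality.

This supercriticality is the obstacle in Agresti's results on regularization by transport noise on $\mathbb T^3$, proved for $\gamma>1$ in [Ag24] and for $\gamma=1$ in [Ag26]. There a suitable noise keeps the solution smooth with high probability. It is natural to ask how bad the dynamics can be without noise. Scaling allows the worst outcome, in which the energy itself reaches scale zero before viscosity can dissipate it. We show that this happens.

**Theorem 1.1** (Loss of energy at fixed viscosity – Informal statement). *Let $1\le\gamma<\frac54$. There are a smooth datum and an arbitrarily small smooth force for which every Leray–Hopf solution of (1.1) violates (1.2). The defect occurs at the first singular time, and it can be any fraction less than one of the initial energy.*

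The precise statement is Theorem 2.1.

### 1.1. Related results

For $\gamma=1$, (1.2) holds under additional assumptions, for instance $u\in L^4_{t,x}$ [Li60], or at a blow-up that is of Type I in time [LS18]. Convex integration produces weak solutions violating (1.2) for all $1\le\gamma<\frac54$ [BV19, LT20], but they are not known to be Leray–Hopf solutions.

Following the program of Córdoba and Martínez-Zoroa on forced singularities (see [CMZ24]), OpenAI [OA26] recently proved blow-up for $\gamma=1$ with a smooth force. A simplified proof is due to Lei and Ren [LR26]. In these works the energy of the collapsing core tends to zero like a power of the remaining time. According to [LR26], Alpöge and Buckmaster have announced an unforced Type I singularity. By [LS18], such a singularity loses no energy.

### 1.2. Novelties and strategy

We take the general mechanism from [OA26]. A slender axisymmetric vortex solves the equations up to a stress, and short wave pulses, amplified from tiny seeds by the Leibovich–Stewartson instability [LS83], supply that stress. The cone condition on the stress, and the use of radial oscillations of the shear to enforce it, also come from [OA26]. No theorem of [OA26, LR26] is used. The new ingredients are the following.

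- *A reservoir.* We store one unit of energy in a thin, almost irrotational core, whose energy is logarithmically large as in [GT88]. The reservoir is spread over many axial scales. It slides toward the singular point and pays for the dissipation of the vortex, which is summable.
- *Radial transport of energy.* The pulses can only dissipate, pointwise. A Lie bracket argument, as in geometric control theory, reduces this constraint to one integral inequality on each horizontal slice.
- *Feedback.* We do not correct the mean flow to all orders. We let it carry a small error and recompute the pulses from the current state. The force only seeds the pulses and removes negligible tails. Frequency truncation is used against the loss of derivatives, as it is in [LR26].

The force is essential to the proof, and it is not compactly supported in space. We claim nothing about the unforced, periodic or stochastic problems.

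### 1.3. Overview

- Section 2: Slender flows and statement of the main result.
- Section 3: A slender vortex carrying a fixed amount of energy.
- Section 4: Realization of the stress during a short time.
- Section 5: The feedback scheme and the proof of Theorem 2.1.

### 1.4. Notation

We use cylindrical coordinates $(r,\theta,z)$ and write $y=(x_1,x_2)$. The Helmholtz projection is $\mathbb P$, and $A=(-\Delta_y)^\gamma$. In the proofs the singular time is $t=0$, and $\tau=-t$. We set

$$a=\frac1{2\gamma},\qquad d=\frac{2-2a}3,\qquad b=1-d,\qquad h=a-d,\qquad \kappa=\frac ba\in\Big[\frac43,\frac32\Big).$$

The condition $\gamma<\frac54$ is equivalent to $h>0$. A quantity is *subpolynomial* if it is $O(\tau^{-\eta})$ for all $\eta>0$, and *flat* if it is $O(\tau^N)$ for all $N$. The symbols $\lesssim$ and $\approx$ hide subpolynomial factors.

## 2. Statement of the main result

### 2.1. Slender flows

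An axisymmetric divergence-free field is described by $U=(\Omega,W)=(u_\theta/r,u_z)$. We regard $\Omega$ and $W$ as radial functions on $\mathbb R^n$, with $n=4$ and $n=2$ respectively. By Bochner's relation, radial Fourier multipliers in $y$ act on them as the same multipliers on $\mathbb R^n$. Set $\Gamma=r^2\Omega$ and

$$u_r=-\frac1r\int_0^rW_z\,r\,dr,\qquad p=-\int_r^\infty\Omega^2r\,dr,$$

$$\mathcal N(U)=\big(u_r(\Omega_r+2\Omega/r)+W\Omega_z,\ \ u_rW_r+WW_z+p_z\big).$$

For a stress $T=(T_\theta,T_z)$ let $\operatorname{Div}T=(r^{-3}(r^2T_\theta)_r,\ r^{-1}(rT_z)_r)$. The *inviscid stress* of $U$ is defined by $\partial_tU+\mathcal N(U)+\operatorname{Div}T=0$, that is,

$$\begin{aligned}r^2T_\theta&=-\partial_t\!\int_0^r\!\Gamma r\,dr-\partial_z\!\int_0^r\!W\Gamma r\,dr-ru_r\Gamma,\\ rT_z&=-\partial_t\!\int_0^r\!Wr\,dr-\partial_z\!\int_0^r\!(W^2+p)r\,dr-ru_rW.\end{aligned}\tag{2.1}$$

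The shear is $g=(r\Omega_r,W_r)$, and the dissipation is $D=-T\cdot g$. With all integrals over $(0,\infty)$ against $r\,dr$, put

$$P=\int W,\quad S=\int\big(W^2-\tfrac12u_\theta^2\big),\quad e=\int\tfrac12(u_\theta^2+W^2),\quad Q=\int W\big(\tfrac12u_\theta^2+\tfrac12W^2+p\big).$$

Then $S=\int(W^2+p)$, and an integration by parts gives

$$\int_0^\infty D\,r\,dr=\partial_\tau e-\partial_zQ.\tag{2.2}$$

Let $\alpha=-2\Omega g_\theta/|g|^2$, and let $\varphi$ be the angle between $T$ and $-g$. At a given point we call the flow

- *stable* if $\alpha>1$;
- *weakly admissible* if $D>0$ and $\alpha>\sin^2\varphi$;
- *admissible* if it is weakly admissible and $\alpha<1$.

A stable flow with $D>0$ is weakly admissible. For $\Gamma>0$, stability is equivalent to

$$(r^2W_r)^2<(r\Gamma_r)(2\Gamma-r\Gamma_r).\tag{2.3}$$

### 2.2. Concentration and loss of energy

**Theorem 2.1** (Failure of the energy balance). *Let $1\le\gamma<\frac54$, $k\in\mathbb N$ and $\varepsilon_0\in(0,\frac14)$. There exist $T_*\in(0,\varepsilon_0)$, a divergence-free $u_0\in C_c^\infty(\mathbb R^3)$, and $f\in C^\infty([0,\infty);H^\infty(\mathbb R^3))$ vanishing for $t\ge T_*$, with*

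$$\tfrac12\|u_0\|_{L^2}^2\le1+\varepsilon_0,\qquad \|f\|_{C^k([0,\infty);H^k)}\le\varepsilon_0,$$

*for which the following hold.*

1. *Problem (1.1) has a solution $u\in C^\infty([0,T_*);H^\infty)$, and along a sequence $t_j\uparrow T_*$,*
$$\liminf_{j\to\infty}\ \frac12\int_{|x|\le(T_*-t_j)^{1/4}}|u(t_j,x)|^2\,dx\ge1.$$
2. *Every Leray–Hopf solution of (1.1), taken weakly continuous in time, satisfies*
$$\tfrac12\|u(T_*)\|_{L^2}^2+\int_0^{T_*}\!\|(-\Delta)^{\gamma/2}u\|_{L^2}^2\,ds\ \le\ \tfrac12\|u_0\|_{L^2}^2+\int_0^{T_*}\!\!\!\int f\cdot u\,dx\,ds-1\ \le\ 2\varepsilon_0.$$

By [Li69], the range of $\gamma$ cannot be extended upward. If smallness of $f$ is not required, one can start from $u_0=0$ by prolonging $u$ backward in time with a cutoff. The proof is completed in Subsection 5.3.

## 3. A slender vortex carrying a fixed amount of energy

Let $\rho=(\tau^{2d}+z^2)^{1/(2d)}$. Set $\iota=3$ if $\gamma=1$, and $\iota=1$ otherwise.

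**Proposition 3.1** (The background flow). *For small $\tau>0$ and $|z|$ there is a smooth $U_0=(\Omega_0,W_0)$ with the following properties. Define $E_0$ and $T_0$ by*
$$E_0=\partial_tU_0+\mathcal N(U_0)+AU_0=-\operatorname{Div}T_0.$$
*In (B1) and (B2) we measure $r,z,t$ and velocities in the units $\rho^a,\rho^d,\rho,\rho^{-b}$, and the hidden factors are subpolynomial in $\rho$.*

- **(B1)** *For $\partial=\partial_t^j\partial_z^k\nabla_y^i$ one has $|\partial\Omega_0|\lesssim\langle r\rangle^{-\kappa-1-i}$, improved to $\langle r\rangle^{-3-i}$ if $j+k\ge1$. Moreover $|\partial W_0|\lesssim1$, $W_0$ is supported in $r\lesssim1$, and $|\partial E_0|\lesssim\langle r\rangle^{-1-n/2-i}$. If $\gamma=1$, then $E_0=0$ on the axis.*
- **(B2)** *One has $\Omega_0\approx\langle r\rangle^{-\kappa-1}$, $|g|\approx r\langle r\rangle^{-\kappa-2}$ and $|T_0|\approx r^\iota\langle r\rangle^{-\iota-1}$. The pair $(U_0,T_0)$ is admissible, with $\cos\varphi,\ \alpha-\sin^2\varphi,\ 1-\alpha\gtrsim1$.*
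- **(B3)** *The energy $2\pi\int_{|z|\le z_0}e\,dz$ is at most $1+o(1)$ as $\tau,z_0\to0$. The energy of $u_\theta$ in a set $\{r\lesssim\tau^a,\ |z|\lesssim\tau^d\}$ is at least $1-o(1)$ as $\tau\to0$.*

*Proof.* For small $q>0$ let $\mathcal L=\log(1/q)$ and $\mathcal K=\exp(\mathcal L^{2/3})$. Given constants $\epsilon$ and $N_*$, define scales $\ell_r,\ell_z,\mathcal U,e_0$ by

$$\ell_r=q^a\mathcal K^{N_*},\qquad \ell_z=\epsilon q\,\mathcal U,\qquad e_0=\ell_r^2\mathcal U^2=\mathcal L^{-4/3}/\ell_z.$$

The logarithmic derivatives of $\ell_r,\ell_z,\mathcal U$ tend to $a,d,-b$. Define $q(\tau,z)$ and $\zeta\in[-1,1]$ by $\tau=q(1-\zeta^2)$ and $z=\ell_z(q)\zeta$. With $\Delta=1-\zeta^2+2d\zeta^2$ one has, up to $o(1)$,

$$q_\tau=\frac1\Delta,\qquad \ell_z\partial_z\log q=\frac{2\zeta}\Delta,\qquad q\,\partial_t\zeta=\frac{d\zeta}\Delta,\qquad \ell_z\partial_z\zeta=\frac{1-\zeta^2}\Delta.\tag{3.1}$$

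In this proof $x=r/\ell_r$. The units of $z$, $t$, velocity and stress are $\ell_z$, $q$, $\mathcal U$ and $\ell_r\mathcal U^2/\ell_z$, so that $\partial_t$ carries a factor $\epsilon$ in (2.1). In these units we call a quantity

- *tame* if it and each of its derivatives is bounded by a power of $\mathcal K$, up to $\tau=0$;
- *definite* if it is bounded below by a power of $\mathcal K$;
- *negligible* if it and its first $(t,z)$-derivatives can be made smaller than any given power of $\mathcal K$ by the choice of the last parameter.

Powers of $\mathcal K$ are subpolynomial. We work in $q\le q_0$, with $q_0$ chosen at the very end. The number $N_*$ is fixed in Step 7, and before that it affects only the $o(1)$ terms.

*Step 1: The outer flow.* Define $V$ by $V(\ell_r(q))=\mathcal U(q)$. Extend it to $(0,\infty)$ so that $-rV'/V\in[1.3,1.5]$ and $V$ is a multiple of $r^{-\kappa}$ for large $r$. Let

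$$\Gamma_0=\frac{2x^2}{1+x^2}\quad(x\le1),\qquad \Gamma_0=\frac{xV(r)}{\mathcal U}+\frac\epsilon x\quad(x\ge1+\epsilon).$$

The two expressions cross transversally in between, and there we take a regularized minimum. Thus $\Omega_r<0$ for all $r>0$.

Choose $w_1,w_2$ with disjoint supports in $(\frac12,\frac34)$ such that $\int w_1x\,dx=0$ and $\int w_1\Gamma_0x\,dx=\int w_2x\,dx=1$. Set
$$W=-j\zeta w_1(x)+P\,w_2(x).$$
Fix $j>0$ so small that (2.3) holds on $0<x\le1$ whenever $P$ is small.

Suppose that $\partial_tP+\partial_zS=0$, and that $P$ and $\partial_zP$ are small in terms of $j$ and $\epsilon$. We claim that, for small $\epsilon$,

$$c\,(j+\epsilon^2x)\le x^2T_\theta\le Cx,\qquad |xT_z|\le C\epsilon x^{-1.3}\qquad(x\ge1-\epsilon).\tag{3.2}$$

The unit $\ell_r^3\mathcal U^2$ of $\int W\Gamma r\,dr$ has logarithmic derivative $h+o(1)$. By (3.1), the term $w_1$ therefore contributes $j(1-\zeta^2+2h\zeta^2+o(1))/\Delta\ge cj$ to $x^2T_\theta$. The tail $\epsilon/x$ decreases in time, because $2a>b$, and it contributes at least $c\epsilon^2(x-1)$. All other terms are $O(\epsilon)$ or are small with $P$. Next, $rT_z=\int_r^\infty p_zr\,dr$. Here only the tail and the layer $|x-1|\le\epsilon$ contribute, since $V$ does not depend on $z$. This proves (3.2).

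Fix $\epsilon\ll j$. Then $T$ is almost parallel to $-g$ on $x\ge1-\epsilon$. The flow is weakly admissible there, it is admissible for $x\ge2$, and $\int_{1-\epsilon}^\infty Dx\,dx\le C_0$. These properties survive errors in $T$ of size $O(\mathcal K^{-1}/x)$.

*Step 2: The reservoir.* We prescribe $S=-\mathcal S_0-\mathcal S_1$ as follows. Let $q_1=\tau$ for $|z|\le Z\ell_z(\tau)$, let $q_1=q(\tau,z/Z)$ for $|z|\ge2Z\ell_z(\tau)$, and interpolate smoothly and evenly in $z$. Take $0\le\psi\in C_c^\infty(1,2)$ with $\int\psi=\frac12$. In physical units, set

$$\mathcal S_0=Ke_0(q_1),\qquad \mathcal S_1=\frac{1+\mathcal L^{-1/4}}{2\pi\,\mathcal L^{2/3}|z|}\ \psi\Big(\frac{\log(|z|/\ell_z)}{\mathcal L^{2/3}}\Big),$$

where in $\mathcal S_1$ the functions $\mathcal L$ and $\ell_z$ are evaluated at $\tau$. Then $2\pi\int\mathcal S_1dz=1+\mathcal L(\tau)^{-1/4}$. Since $q_1\le Cq$, we can fix $K$ independently of $Z$ so that

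$$1+\tfrac12\int\Gamma_0^2\,\frac{dx}x\ \le\ \frac{\mathcal S_0+\mathcal S_1}{e_0(q)}\ \le\ C_Z\mathcal L^{2/3}.\tag{3.3}$$

Define $P=-\int_\tau^{q_0}\partial_zS\,d\tau'$, so that $\partial_tP+\partial_zS=0$. In local units, $\partial_z\mathcal S_0$ and $\partial_z^2\mathcal S_0$ are $O(Z)$ and supported in $\tau\le CZ^{-2}q$. The same derivatives of $\mathcal S_1$ are $O(\mathcal L^{2/3})$ and supported in $\tau\le q/\mathcal K$. Hence $P$ and $\partial_zP$ are $O(1/Z)$, and we fix $Z$ as required in Step 1. On the support of $\mathcal S_1$ one has $q/\tau\le\mathcal K^C$, so $S$ and $P$ are tame.

The corresponding energy density is $e_*=\mathcal S_0+\mathcal S_1+\frac32\int W^2r\,dr$. On a fixed small interval $|z|\le z_1$,

$$\partial_\tau\int e_*\,dz=\frac{\mathcal L^{-5/4}}{8\pi\tau}+O\Big(\frac{\mathcal L^{-4/3}}\tau\Big),\qquad \mathcal L=\mathcal L(\tau).\tag{3.4}$$

The main term comes from $\mathcal S_1$. The other terms have $\tau$-derivative bounded by $Ce_0/q+C\,\mathcal U|\partial_zS|$, and the $z$-integral of this is $O(\mathcal L^{-4/3}/\tau)$.

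Let $\mathcal D$ be $(C_0+2)e_0\mathcal U/\ell_z$ plus a multiple of an even nonnegative bump function of $z/\ell_z(\tau)$. Choose the multiple so that $\int\mathcal D\,dz=\partial_\tau\int e_*dz$. By (3.4) it is positive for small $\tau$. Then

$$Q_*=\int_0^z(\partial_\tau e_*-\mathcal D)\,dz'$$

is odd, and equals $-\int_z^{z_1}(\partial_\tau e_*-\mathcal D)\,dz'$ for $z>0$. The second expression shows that $Q_*$ is tame.

*Step 3: Realization of $S$ and $Q_*$.* Let $\theta_1=\mathcal K^{-N}$ and

$$G=\chi(x)\frac{x^2}{\theta_1^2+x^2}-c\,\chi_1(x).$$

Here $\chi=1$ on $[0,\frac14]$ and $\chi=0$ beyond $\frac12$, $\chi_1$ is a bump in $(\frac14,\frac12)$, and $c$ is chosen so that $\int Gx\,dx=0$. Replace $\Gamma_0$ by $\Gamma_0+\varsigma G$. The requirement $S=-\mathcal S_0-\mathcal S_1$ is a quadratic equation for $\varsigma$. We have $\int G^2dx/x=N\mathcal L^{2/3}+O(1)$ and $\int\Gamma_0G\,dx/x=O(1)$. By (3.3), the positive root is tame, definite and $O(N^{-1/2})$.

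For large $N$ the flow remains stable on $x\le1$. On $[\frac14,\frac12]$ the change is small. On $(0,\frac14]$ both factors in (2.3) are linear in $\Gamma$ and positive for each summand. The integrals entering $T_\theta$ are unchanged for $x\ge\frac12$, so (3.2) holds, and $e=e_*$.

Now add $\vartheta w_3(x/\theta_1)$ to $W$, where $w_3\in C_c^\infty(0,\infty)$ satisfies $-\frac12\int w_3(s)(1+s^2)^{-2}s\,ds=1$. This changes $Q$ by $\vartheta\varsigma^2$, up to a negligible error. Choose $\vartheta$ so that $Q=Q_*$ up to this error. Then $|\vartheta|\le\mathcal K^C$ with $C$ independent of $N$. Since $\theta_1\vartheta$ is negligible, (2.3) persists and the other integrals change negligibly. By (2.2), in local units,

$$\int_0^\infty Dx\,dx\ge C_0+\tfrac32.\tag{3.5}$$

*Step 4: The axis.* We arrange that the two components of $\partial_tU+\mathcal N(U)$ have definite signs on the axis. In terms of the axis values $w=W$, $\Pi=-p$ and $\Omega_*=\Omega$, we want

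$$\partial_t\Omega_*+w\partial_z\Omega_*-w_z\Omega_*<0<\partial_tw+ww_z-\Pi_z.\tag{3.6}$$

First we solve (3.6) with $\ell_z$ replaced by $q^d$, so that (3.1) is exact. For $w=q^{-b}\hat w(\zeta)$, the function $(\partial_t+w\partial_z)\zeta$ has the sign of $\Theta=d\zeta+\hat w(1-\zeta^2)$. If $\hat w=1$, then $\Theta$ has a single zero $\zeta_0\in(-1,0)$, and it is increasing there. Take an even $\phi\in C_c^\infty(\mathbb R)$ with $s\phi'(s)\ge0$ and $\phi''(0)=1$, and set

$$\Psi=q^{d-b}B\vartheta^2\phi\Big(\frac{\zeta-\zeta_0}\vartheta\Big),\qquad w=q^{-b}+\Psi_z,\qquad \Pi=\tfrac12w^2+\Psi_t,$$

with constants $B\gg1$ and $\vartheta\ll1/B$. Then $\Pi\ge cq^{-2b}$, and the right side of (3.6) equals $\partial_tq^{-b}>0$.

The new $\Theta$ has the sign of $\zeta-\zeta_0$ outside an interval of length $O(B\vartheta^2)$, and inside that interval $\Theta'\ge cB$ and $qw_z\ge cB$. So $\Theta$ has one zero $\zeta_1$. For $B$ large and then $B'$ large, $\Omega_*=q^{-1-h}e^{-B'(\zeta-\zeta_1)^2}$ satisfies the left inequality in (3.6).

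Now define $\tilde q,\tilde\zeta$ as $q,\zeta$ were defined, but with $\tilde\ell_z=\mathcal K^{N'}\ell_z$. Use the same profiles in $\tilde\zeta$, with amplitudes $\tilde\ell_z/\tilde q$ for $w$, its square for $\Pi$, and $\mathcal K^{N''}\mathcal U/\ell_r$ for $\Omega_*$, all evaluated at $\tilde q$. Logarithmic derivatives change by $o(1)$, so (3.6) still holds, and these functions are tame. Choose $N'$ so that $\Pi\ge2|p(0)|$, where $p(0)$ is the axis pressure after Step 3.

To realize these values, fix a large constant $\ell$ and let $G_2(s)=s^2(1+s^2)^{-1/2}(1+s^2/\ell^2)^{-1/2}$. Define $K_2$ and $\theta_2$ by

$$K_2^2\int_0^\infty G_2^2s^{-3}ds=\Pi+p(0),\qquad \theta_2=K_2/\Omega_*.$$

The integral is comparable to $\log\ell$. Add $\chi(x)K_2\theta_2G_2(x/\theta_2)$ to $\Gamma$ and $w\,w_4(x/\theta_2)$ to $W$. Here $w_4=1$ on $[0,1]$, $w_4=0$ beyond $\ell$, and $|sw_4'|\le2/\log\ell$.

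On $1\le x/\theta_2\le\ell$, the right side of (2.3) is at least $\frac3{16}K_2^2x^2$, and the left side is at most $CK_2^2x^2/\log\ell$. So the flow stays stable. For large $N''$, the changes in the radial integrals and the relative errors in the axis values are negligible. Hence, on $0<x\le2x_1$ for a definite $x_1$,

$$g=(-c_1x^2,\,0),\qquad T=(c_2x^2,\,-c_3x),\tag{3.7}$$

up to negligible relative errors in each component, with definite $c_i>0$. In particular $D>0$ there.

*Step 5: Radial transport of energy.* Let $\chi_I$ be a cutoff equal to one on $[2x_1,1-\epsilon]$ and supported in $(x_1,1-\frac\epsilon2)$. By (3.5), $\int\chi_IDx\,dx\ge1$ if $x_1$ is small. So there is a definite $c_I>0$ for which $F=\int_0^r\chi_I(c_I-D)r\,dr$ is supported in the same interval. We modify the flow so that $D$ becomes $D+r^{-1}F_r=(1-\chi_I)D+c_I\chi_I$, up to an arbitrarily small error.

For a scalar function $\phi$ let $Y(\phi)=-\operatorname{Div}(\phi g^\perp)$ and $\mathcal B\phi=g^\perp\cdot g[Y(\phi)]$, where $g[\cdot]$ denotes the shear of a flow. The operators $-\operatorname{Div}$ and $g[\cdot]$ are adjoint for the kinetic energy pairing. Hence $\mathcal B$ is symmetric in $L^2(r\,dr)$, and

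$$\mathcal B\phi=-r^{-1}(r|g|^2\phi_r)_r+c(r,z,t)\phi.$$

Let $\phi_2$ be a cutoff equal to one on $\operatorname{supp}\chi_I$ and supported in $(x_1/2,1)$. Let $\phi_1=\phi_2\int_0^r2F/(r|g|^2)\,dr$. Then

$$-\tfrac12(\phi_2\mathcal B\phi_1-\phi_1\mathcal B\phi_2)=r^{-1}F_r.$$

We multiply $\phi_1$ and $\phi_2$ by reciprocal functions of $q$ so that they have the same physical dimension. Take a partition $\sum_m\chi_m(q)^2=1$ with $\chi_m$ supported where $2^mq\in(\frac12,2)$, and frequencies $\omega_m=2^m\mathcal K(2^{-m})^{N}$ with a new $N$. Add to $U$

$$\sum_m\omega_m^{-1/2}\chi_m\big(Y(\phi_1)\sin\omega_mt-Y(\phi_2)\cos\omega_mt\big).$$

The phases do not depend on $z$, so $\mathcal N(U)$ changes by $O(\mathcal K^{C-N/2})$. Up to an error of the same order, $T$ changes by

$$\sum_m\omega_m^{1/2}\chi_m(\phi_1\cos\omega_mt+\phi_2\sin\omega_mt)\,g^\perp.$$

This is orthogonal to the old shear. So $D$ changes by $r^{-1}F_r$, by $O(\mathcal K^{C-N/2})$, and by finitely many terms with tame coefficients that oscillate at frequencies $2\omega_m$ or $\omega_m\pm\omega_{m+1}$.

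Each oscillating term is cancelled by a stress parallel to $g$ with the same frequency. Such a stress is produced by adding to $U$ minus the Div of its oscillating time primitive, which is $O(\mathcal K^{C-N})$.

For large $N$ the flow is still stable on $x\le1$. Outside $\operatorname{supp}\phi_2$, (2.1) shows that $T$ changes by $O(\mathcal K^{C-N/2}\min(x,1/x))$, and $T_\theta$ does not change near the axis. The flow is now weakly admissible for all $x>0$, with definite margins away from the axis.

*Step 6: From weak admissibility to admissibility.* First add $K_3x\chi(x/\theta_3)$ to $W_x$, with $K_3$ a large power of $\mathcal K$ and $\theta_3$ negligible. The form of $T$ in (3.7) is preserved. On $x\le\theta_3$ we have $D>0$ and $T\times g=O(\mathcal K^Cx^3)$, whereas $-2\Omega g_\theta|T|^2\ge\mathcal K^{-C}x^4$. So the flow stays weakly admissible. We take $K_3$ so large that

$$4\Omega(0)\max(c_1/K_3,\ c_2/c_3)\le K_3.\tag{3.8}$$

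Then $\alpha\le\frac23$ on $x\le\theta_3/4$, and it remains to treat $\theta_3/8\le x\le3$.

Write $-g/\Omega=\bar G(1,\bar t)$ with $\bar G>0$, and put $\bar\varkappa=\bar G(1+\bar t^2)=2/\alpha$. Let $\hat T=T/|T|$ and $\bar D=\hat T_\theta+\bar t\hat T_z$, which is definite. Let $\mathsf P_\varrho$ be the Poisson kernel on the circle, normalized to have mean one. For $0\le\mathsf v\le3/\bar G$ set

$$t(s)=\bar t+\frac{\bar D}{2\hat T_z}(\mathsf P_\varrho(s)-1),\qquad \varrho=\hat T_z\Big(\frac{2\mathsf v}{\bar D^2+2\mathsf v\hat T_z^2}\Big)^{1/2}.$$

This loop is a tame function of the data and of $\sqrt{\mathsf v}$, also at $\hat T_z=0$. It has mean $\bar t$ and variance $\mathsf v$, and $\hat T_\theta+t\hat T_z\ge\bar D/2$.

Put $\varkappa=\bar\varkappa+\bar G\mathsf v$ and $G(s)=\varkappa/(1+t(s)^2)$. The measure $(\bar G/G)\,ds/2\pi$ has mass one, and the loop $-\Omega G(1,t)$ has mean $g$ with respect to it. Along this loop $\alpha=2/\varkappa$ and $\cos^2\varphi\ge c_4$, for a small definite $c_4$. Choose

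$$\bar G\mathsf v=\chi_2\Big(\frac{\bar\varkappa-2}{c_4}\Big)^2\Big(2+\frac32c_4-\bar\varkappa\Big),$$

where $\chi_2=1$ on $(-\infty,\frac12]$ and $\chi_2=0$ on $[1,\infty)$. Where $\mathsf v>0$ we have $2+\frac12c_4\le\varkappa\le2+\frac32c_4$. Where $\mathsf v=0$ the loop is constant and $\varkappa\ge2+c_4$. In both cases the loop is admissible, with definite margins. Near the ends of the interval $\mathsf v=0$.

Reparametrize the loop by the above measure. Let $H(x,s)$ be the mean-zero primitive in $s$ of its deviation from $g$, and add $N^{-1}(H_\theta/x,H_z)(x,Nx)$ to $U$, where $N$ is now a large power of $\mathcal K$. The new shear follows the loop up to $O(\mathcal K^C/N)$. The integrals in (2.1) change by $O(\mathcal K^C/N)$. So do their $(t,z)$-derivatives, because the only terms of order one in the integrands oscillate with mean zero. Hence the new flow is admissible everywhere.

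*Step 7: Viscosity.* In local units the viscosity is $\nu=\epsilon\mathcal K^{-2\gamma N_*}$. The components of $AU$ are tame and decay like $x^{-2.3-2\gamma}$ and $x^{-2-2\gamma}$. They contribute $O(\nu\mathcal K^C\min(x,1/x))$ to the stress, and $O(\nu\mathcal K^Cx^2)$ to $T_\theta$ near the axis. For large $N_*$ admissibility persists. If $\gamma>1$, this defines $U_0$.

If $\gamma=1$, the full stress is $T+\nu g$, and we make one more modification. Let $g^\circ=(-c_1x^2,K_3x)$ and $T^\circ=(c_2x^2,-c_3x)$ be the exact leading Taylor terms at the axis. Let $\chi_4(x)=\tilde\chi(x/\theta_4)$, where $\theta_4$ is negligible and $\tilde\chi$ is a decreasing cutoff equal to $1-s^2$ near zero. Add $-\chi_4(g^\circ+T^\circ/\nu)$ to the shear, integrating from the axis. Cut off the resulting negligible constant at $x\sim\theta_3/8$, and restore $p(0)$ by a negligible bump in $\Omega^2$ at the same place.

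The axis values of $\Omega,W,p$ are unchanged, and hence so is $T^\circ$. On $\operatorname{supp}\chi_4$,

$$T_0=(1-\chi_4)(T^\circ+\nu g^\circ)+O(\mathcal K^C)(x^4,x^3),$$

with $C$ independent of $\theta_4$. The first term dominates, since $1-\chi_4\ge c\min(1,x^2/\theta_4^2)$. The shear is, to leading order, a convex combination of $g^\circ$ and $-T^\circ/\nu$. By (3.8), $\alpha$ is definite and at most $\frac23$, while $\sin\varphi=O(\mathcal K^Cx)$. So the flow is admissible, $|T_0|\approx x^3$ near the axis, and $E_0$ vanishes on the axis.

*Conclusion.* Properties (B1) and (B2) follow from the construction, since $q\approx\rho$. For (B3), the final energy density and the swirl energy density both equal $\mathcal S_1+O(e_0)$. The swirl energy density in $x\ge3$ is $O(e_0)$. Finally, $\int e_0\,dz$ is $o(1)$ both over $\operatorname{supp}\mathcal S_1$ and over $|z|\le z_0$. ∎

From now on $U_0$ is multiplied by a cutoff equal to one on $|z|\le z_0/2$ and supported in $|z|\le z_0$. Where this cutoff acts, $\rho$ is bounded below. There we use only the bounds in (B1) other than the improved decay and the vanishing on the axis, and these remain valid.

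## 4. Realization of the stress during a short time

### 4.1. Parameters and norms

We choose $\eta>0$ small depending on $\gamma$, then $\delta>0$ small, and then $p_0<\infty$ with $1/p_0\le\delta\eta$. Let $\omega=\gamma-1$ if $\gamma>1$, and $\omega=\frac14$ if $\gamma=1$. Set

$$\varepsilon=\tau^h,\quad R=\tau^{-\delta},\quad \Lambda=R^\eta,\quad L=R\Lambda,\quad \mu=R\Lambda^2,\quad R_1=R^{5/2},\quad m_0=R^{-2-\omega}.$$

Exponents denoted by $C$ in powers of $R$ depend only on $\gamma$. Thus $R^C$ is smaller than any fixed negative power of $\varepsilon$ that we need.

Let $\bar\rho=(\rho^{-1}+(R^5\tau)^{-1})^{-1}$. *Local units* are now those of Proposition 3.1, with $\bar\rho$ in place of $\rho$. In local units put $\varpi=\min(\langle r\rangle,R_1)$ and $\varrho=\min(1,r+1/R)$. For functions on $\mathbb R^n$ define

$$|f|_X=\|f\|_{H^1}+\|\varpi^{n/2}f\|_\infty+\|\varrho\,\varpi^{n/2+3/4}\nabla f\|_\infty,\qquad |f|_Y=\|f\|_{L^2}+\|\varpi^{n/2+3/4}f\|_\infty.$$

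The reciprocals of these weights are $A_1$ weights, uniformly in $R$. The standard bounds for the kernel of $e^{-sA}$ therefore give

$$|e^{-sA}f|_X\lesssim\min(|f|_X,\ s^{-a}|f|_Y)\qquad(0<s\le2).\tag{4.1}$$

In the variable $z$ we use the norm $\|\cdot\|_Z=\|\cdot\|_{L^{p_0}(dz)}+\tau\|\cdot\|_{L^2(dz)}$, and we write $\|f\|=\big\||f|_X\big\|_Z$.

For $\beta=(i,k)$ let $\partial^\beta=(\tau^a\nabla_y)^i\bar\rho^{\,dk}\partial_z^k$, in physical variables. For $K\ge0$ define

$$\widetilde M^K_\beta=R^i\mu^{|\beta|}\Lambda^{(|\beta|-K)_+},\qquad M_0^K=1,\qquad M_\beta^K=\widetilde M^K_\beta/\mu\quad(\beta\ne0).$$

Both families satisfy $M_\beta M_{\beta'}\le M_{\beta+\beta'}$, and $M^K_\beta\le\Lambda M_\beta^{K+1}$. By Sobolev's inequality, a family of bounds with these weights in $Z$ implies the same bounds in $L^\infty_z$, with the loss of a factor $\Lambda$.

A *state* at time $t$ is an axisymmetric divergence-free $u\in H^\infty$. We write $U=(u_\theta/r,u_z)$ and $v=U-U_0(t)$. We regard $u_re_r$ as a third component of $v$, measured only in $L^2_y$. The state is *$K$-regular* if

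$$\|\partial^\beta v\|\lesssim m_0M^K_\beta\qquad\text{for all }\beta.$$

The hidden factors in all conclusions below depend only on those in the hypotheses. To a state we associate the stress $T$ defined by

$$-\operatorname{Div}T=E_0+E',\qquad E'=\mathcal N(U)-\mathcal N(U_0),\qquad T'=T-T_0.$$

**Lemma 4.1** (Dependence of the stress on the state). *Let $m=|v|_X+|\partial_zv|_X\le R^{-3/2}$. In local units, $|E'|_Y\lesssim m$. Where $\rho\le2R^5\tau$ one also has*

$$|\mathbf 1_{r\ge R_1}E'|_Y\lesssim R^{-4/3}m,\qquad |T'|\lesssim m\min(r,1/r)\quad(r\le2R_1).$$

*For a $K$-regular state the same bounds hold for the derivatives $\partial^\beta$, in the norm $Z$, with $m_0M^K_{\beta+(0,1)}$ in place of $m$. For $T'$ the derivative bounds are asserted on $r\ge1/R$.*

*Proof.* Let $u_r'$ and $p'$ be the changes in the radial velocity and the pressure. The definitions and the Cauchy–Schwarz inequality give

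$$|u_r'|\lesssim m\min(r,1),\qquad |p'|+|p_z'|\lesssim m\langle r\rangle^{-\kappa-1}+m^2\langle r\rangle^{-2}.$$

The background radial velocity is $\lesssim\min(r,1)$, and it is $\lesssim1/r$ where $\rho\lesssim\bar\rho$. The gradient of $v$ enters $E'$ only through $u_r\partial_rv$, which compensates the weight $\varrho$. Inserting these bounds and (B1) gives $|E'|_Y\lesssim m$.

On $r\ge R_1$ one has $W_0=0$. The quadratic terms gain a factor $m$, and the terms containing the background radial velocity or $\partial_z\Omega_0$ gain $R_1^{-1}$. The remaining terms are $p_z'$ and $u_r'(\partial_r\Omega_0+2\Omega_0/r)$. They gain $R_1^{3/4-\kappa}\le R^{-35/24}$.

For $r\le1$ the bound on $T'$ follows from the bound on $E'$. For $1\le r\le2R_1$, the conservation form (2.1) gives $|rT_z'|\lesssim m$ and $|r^2T'_\theta|\lesssim mr^{2-\kappa}+m^2r$.

The derivative bounds follow from Leibniz' rule, with one factor of each quadratic term estimated in $L^\infty_z$. Near the axis we use $u_r\partial_r=(u_r/r)\,y\cdot\nabla$ and $u_r/r=-\int_0^1W_z(sy)s\,ds$. ∎

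### 4.2. One cycle of pulses

Let $\chi_*=(\chi_c\chi_e\chi_f)^2$, with smooth cutoffs as follows, in local units:

- $\chi_c$ passes from $0$ to $1$ on $1/R\le r\le2/R$;
- $\chi_e$ passes from $1$ to $0$ on $R_1\le r\le2R_1$;
- $\chi_f$ passes from $1$ to $0$ on $R^5\tau\le\rho\le2R^5\tau$.

We say that $f\in\mathcal C^K(\lambda)$ if $\big\|\|\partial^\beta f\|_{L^2_y}\big\|_Z\lesssim\lambda\widetilde M^K_\beta$ for all $\beta$. Here $y$, time and velocities are measured in the units $\tau^a$, $\tau$ and $\tau^{-b}$.

**Proposition 4.2** (One cycle). *Let $\sigma=\tau^{1+h}R^{C_1}$, with $C_1$ large. To a $0$-regular state $u$ at time $t$, with $\tau$ small, one can associate a divergence-free $u^\sharp\in C^\infty([t,t+2\sigma];H^\infty)$ with the following properties.*

1. *One has $u^\sharp(t)=u$, and $u^\sharp$ is axisymmetric on $[t+\sigma,t+2\sigma]$.*
2. *Each space-time derivative of $u^\sharp$ is bounded in $L^2$ by a power of $\tau$, and $|\nabla u^\sharp|\le\tau^{-2}$.*
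3. *Each space-time derivative of $\partial_tu^\sharp+\mathbb P\operatorname{div}(u^\sharp\otimes u^\sharp)+(-\Delta)^\gamma u^\sharp$ is flat in $L^2$.*
4. *If $u$ is $K$-regular, then*
$$u^\sharp(t+\sigma)-e^{-\sigma A}u=-\sigma\big(\mathcal N(U)+\operatorname{Div}(\chi_*T)\big)+\sigma\mathcal R,\qquad \mathcal R\in\mathcal C^K(\varepsilon^{1/4}).$$
*Here a pair $(\Omega,W)$ is identified with the field $r\Omega e_\theta+We_z$.*

*Proof.* Rescale all space variables by $\tau^a$, time by $\tau^{1+h}$ and velocities by $\tau^{-b}$, and call the new time $s$. The viscosity becomes $\varepsilon$. We keep the norm $Z$ and the operators $\partial^\beta$ in the original variables. We fix $K$ and write $O(\lambda)$ for membership in $\mathcal C^K(R^C\lambda)$. In particular $u=O(1)$.

*Step 1: Calculus of slender fields.* Products and $\nabla_y$ cost a factor $R^C$, while $\partial_z$ gains a factor $\varepsilon R^{C}$. For an axisymmetric divergence-free field of size $O(1)$, the divergence constraint shows that $u_re_r$ and its derivatives are $O(\varepsilon)$ in $L^\infty$.

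The classes $\mathcal C^K$ are preserved by multipliers $\mathsf m(\xi,\xi_3)$ satisfying $|\xi_3^j\partial_{\xi_3}^j\mathsf m|\le C_j$ for all $j$. Without the weights $\bar\rho^{\,dk}$, this is the Hilbert-valued Mikhlin theorem [BL76, Theorem 6.1.6]. To include the weights, split the function at distance $c\bar\rho^{\,d}$ from the point $z$. The weight is essentially constant on the near part. On the far part we differentiate the kernel, whose $k$-th derivative has operator norm $O(|z|^{-1-k})$, and use the maximal function.

It follows that $((-\Delta)^\gamma-A)u=O(\varepsilon^2)$. Moreover,

$$\mathbb P(Ge_z)=Ge_z+O(\varepsilon^{1/3})\tag{4.2}$$

if $G=O(1)$ satisfies the same bounds in $L^{4/3}_y$, or is the horizontal divergence of an $O(1)$ field. Indeed, the part of $G$ with $|\xi|\le\varepsilon^{2/3}$ is $O(\varepsilon^{1/3})$ by Bernstein's inequality. On the remaining part, $\mathbb P-1$ contains the factor $\xi_3/|\xi|$.

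For an axisymmetric symmetric tensor $\Sigma$, let $\pi=\Delta_y^{-1}\operatorname{div}_y\operatorname{div}_y\Sigma_{yy}$. Removing $\nabla\pi$ gives

$$\mathbb P\operatorname{div}\Sigma=\Big(\frac{(r^2\Sigma_{r\theta})_r}{r^2}+\partial_z\Sigma_{\theta z}\Big)e_\theta+\mathbb P\Big[\Big(\frac{(r\Sigma_{rz})_r}r+\partial_z(\Sigma_{zz}-\pi)\Big)e_z+\partial_z\Sigma_{rz}\,e_r\Big].\tag{4.3}$$

For $\Sigma=u\otimes u$, the entries with an index $r$ are $O(\varepsilon)$, and $\pi=-p+O(\varepsilon)$. Also $\Sigma$ and $\pi$ are $O(1)$ in $L^{4/3}_y$. So $\mathbb P\operatorname{div}(u\otimes u)$ is $O(\varepsilon)$, it is Lipschitz in $u$ with constant $\varepsilon R^C$, and it equals $\mathcal N(U)+O(\varepsilon^{4/3})$. Similarly, an $O(\varepsilon)$ tensor supported in $r\le R^C$ contributes $\operatorname{Div}(\Sigma_{r\theta},\Sigma_{rz})+O(\varepsilon^{4/3})$.

*Step 2: Patches and phases.* On $\operatorname{supp}\chi_*$, (B2) and Lemma 4.1 show that $v$ changes $\Omega$, $g$, $\alpha$ and $T$ by a relative amount at most

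$$\Lambda^Cm_0\,(R^2+R_1^{3/4})\le R^{-\omega/2}.$$

So $(U,T)$ is admissible there, with margins $\gtrsim1$, and

$$|\partial^\beta g|\lesssim|g|M_\beta^{K+1},\qquad |\partial^\beta\Omega|\lesssim\Omega M_\beta^{K+1},\qquad |\partial^\beta T|\lesssim|T|\widetilde M^K_\beta.\tag{4.4}$$

Cover $\operatorname{supp}\chi_*$ by at most $R^C$ patches, of physical size $\tau^a/(R\mu)$ in $r$ and $\bar\rho^{\,d}/\mu$ in $z$. Let $\sum\chi_l^2=1$ be a subordinate partition. On a patch, $g$ and $\Omega$ vary by a relative amount $\lesssim1/\mu$. Let $g_l$ be the shear at its centre.

Each patch receives two pulses, labelled $\pm$, and different pulses occupy disjoint time intervals. For one pulse, measure $s$ from the centre of its interval and set

$$\Phi=k_\theta(\theta-s\Omega)+k_z(z-sW)+k_0r,\qquad k_\theta\in\mathbb Z,$$

with $\Omega,W$ taken from the state $u$. Up to a relative error $\varepsilon R^C$, $\nabla\Phi$ equals $\mathbf k=k_{\tan}(\mathsf pe_r+\mathbf e)$. Here $k_{\tan}\mathbf e=(k_\theta/r)e_\theta+k_ze_z$ with $|\mathbf e|=1$, and $\partial_s\mathsf p=-g\cdot\mathbf e$. At the centre of the patch we require

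$$e_r\times\mathbf e=g/|g|+O(1/L),\qquad g\cdot\mathbf e=\mp|g|/L,\qquad \mathsf p(0)=\pm\mathsf p_*,$$

with $\mathsf p_*\approx1$ to be chosen.

*Step 3: The amplitude equation.* For a harmonic $\mathbf ae^{\mathrm i\nu\Phi}$, $\nu\ne0$, the model equation is

$$\mathbf a'+(\nabla u)^{\top}\mathbf a+\operatorname{curl}u\times\mathbf v+|\nu|^{2\gamma}\varepsilon|\mathbf k|^{2\gamma}\mathbf a=0.\tag{4.5}$$

Here $u$ is replaced by the columnar flow $r\Omega e_\theta+We_z$ with $z$ frozen, the prime is the derivative along that flow, and $\mathbf v$ is the projection of $\mathbf a$ onto $\mathbf k^\perp$. Since $\mathbf k'=-(\nabla u)^\top\mathbf k$, the system is triangular. The coefficient of $\mathbf k$ in $\mathbf a$ solves a damped scalar equation with a source linear in $\mathbf v$.

Write $\mathbf v=V_1(e_r-\mathsf p\mathbf e)/(1+\mathsf p^2)+V_2\,e_r\times\mathbf e$, and use the time unit $1/|g_l|$. Projecting (4.5) onto these two vectors gives

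$$V_1'=-\mathsf aV_2-|\nu|^{2\gamma}\mathsf dV_1,\qquad V_2'=-\frac{\mathsf bV_1}{1+\mathsf p^2}-|\nu|^{2\gamma}\mathsf dV_2,\tag{4.6}$$

where

$$\mathsf a=\frac{2\Omega\,\mathbf e\cdot e_z}{|g_l|},\qquad \mathsf b=\frac{g\cdot(e_r\times\mathbf e)}{|g_l|}-\mathsf a,\qquad \mathsf d=\frac{\varepsilon|\mathbf k|^{2\gamma}}{|g_l|}.$$

Since $\Omega/|g|\lesssim R$, we have $|\mathsf a-\alpha|+|\mathsf b-(1-\alpha)|\lesssim1/\Lambda$. Let $\lambda=(\mathsf{ab}/(1+\mathsf p^2))^{1/2}$. Choose $k_{\tan}$ so that $\mathsf d=\lambda$ at the centre when $s=0$. Then $R^{-C}\varepsilon^{-a}\le|\mathbf k|\le R^C\varepsilon^{-a}$, and rounding $k_\theta$ to an integer is harmless.

We use the interval $|s|\le s_0=L^{1/2}\Lambda^{1/4}$. On it $|\mathsf p|$ increases at a rate $\approx1/L$, so $(\lambda-\mathsf d)'\approx-1/L$. The envelope

$$\mathsf E(s)=\exp\int_0^s(\lambda-\mathsf d),$$

computed at the centre, is bounded, and it is flat for $|s|\ge s_0/2$.

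The quantity $(\mathsf bV_1^2/(1+\mathsf p^2)+\mathsf aV_2^2)^{1/2}$ grows at a rate at most $\lambda-\mathsf d$, up to an error $\lesssim1/L$. The coefficients vary over the patch by $\lesssim s_0/\mu$, and $s_0^2/\mu=\Lambda^{-1/2}$. Hence the propagator of (4.6) from $s'$ to $s\ge s'$ is $\lesssim\mathsf E(s)/\mathsf E(s')$, for every $\nu\neq0$.

By (4.4), for $\beta\ne0$ the derivative $\partial^\beta$ of the coefficients is $\lesssim s_0\widetilde M^K_\beta/\mu$. Each use of Duhamel's formula costs another factor $s_0$, and $s_0^2\le\mu$. Let $\mathcal W(\lambda_0)$ denote the amplitudes supported in the patch with $|\partial^\beta\mathbf a|\lesssim\lambda_0\mathsf E(s)\widetilde M_\beta^K$ for all $\beta$. We have shown that (4.5), with zero data at $-s_0$ and a source in $\mathcal W(\lambda_0)$, has a solution in $\mathcal W(R^C\lambda_0)$.

*Step 4: Matching the stress.* For $\nu=1$, start (4.6) at $-s_0$ from $\mathsf E(-s_0)$ times its growing eigenvector. The ratio $\mathsf r=-V_2/V_1$ solves $\mathsf r'=\mathsf b/(1+\mathsf p^2)-\mathsf a\mathsf r^2$. It therefore stays within a distance $\lesssim1/L$ of the stable equilibrium, and $V_1\approx\mathsf E$.

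Let $\chi(s)$ be a cutoff supported in $|s|<s_0$ and equal to one on $|s|\le s_0/2$. Up to an error that is a negative power of $R$, the impulse $I_\pm=2\int\chi^2\,\mathbf v_r(\mathbf v_\theta,\mathbf v_z)\,ds$ has the direction of

$$-\frac g{|g|}\mp\frac{\mathsf p_*}{\sqrt{1+\mathsf p_*^2}}\sqrt{\frac\alpha{1-\alpha}}\ \mathbf e.$$

Admissibility says that $\cos\varphi>0$ and $\tan^2\varphi<\alpha/(1-\alpha)$. So, for a suitable $\mathsf p_*\approx1$, we have $T=c_+I_++c_-I_-$ with $c_\pm\approx|T|/|I_\pm|$.

Multiply the two solutions by $\chi_c\chi_e\chi_f\chi_l(\sigma c_\pm)^{1/2}$, with all quantities in the rescaled units, and add the conjugate harmonics. The total impulse of all pulses is then exactly $\sigma\chi_*T$. The rescaled stress is $O(\varepsilon)$, so the amplitudes belong to $\mathcal W(R^C\varepsilon^{1/2})$. For large $C_1$, all pulses fit into $(t,t+\sigma)$.

*Step 5: Corrections of all orders.* We look for a solution $\bar u+\sum\chi\,\mathbb P\mathbf n$, summed over the pulses. Here $\bar u$ is axisymmetric with $\bar u=u$ initially, and each $\mathbf n$ is a finite sum of nonzero harmonics. With $w=\mathbb P\mathbf n$, consider

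$$\partial_s\mathbf n+\bar u\cdot\nabla\mathbf n+(\nabla\bar u)^\top\mathbf n+\operatorname{curl}\bar u\times w+\operatorname{div}\big(w\otimes w-\langle w\otimes w\rangle\big)+\varepsilon(-\Delta)^\gamma\mathbf n=0,\tag{4.7}$$

$$\partial_s\bar u+\mathbb P\operatorname{div}\Big(\bar u\otimes\bar u+\sum\chi^2\langle w\otimes w\rangle\Big)+\varepsilon(-\Delta)^\gamma\bar u=0,\tag{4.8}$$

where $\langle\cdot\rangle$ denotes the zeroth harmonic. Since $\operatorname{curl}w=\operatorname{curl}\mathbf n$, the second, third and fourth terms of (4.7) differ from $\bar u\cdot\nabla w+w\cdot\nabla\bar u$ by a gradient. So (4.7) and (4.8) imply the NSEs, up to terms containing $\chi'$ or $\chi^2-\chi$. Those terms are flat because of the envelope.

On oscillating functions we replace $\mathbb P$ and $(-\Delta)^\gamma$ by their asymptotic expansions [Ta81, Chapter VIII]. For either symbol $\mathsf m$,

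$$\mathsf m(D)(\mathbf ae^{\mathrm i\nu\Phi})\sim e^{\mathrm i\nu\Phi}\Big(\mathsf m(\nu\nabla\Phi)\mathbf a+\sum_{j\ge1}\mathsf m_j\mathbf a\Big).$$

Here $\mathsf m_j$ is a differential operator of order at most $j$ and of relative size $(R^C/|\mathbf k|)^j$. The remainder after $j$ terms is $\lesssim\tau^{-C_k}(R^C/|\mathbf k|)^j$ in $H^k$. The expansion applies uniformly after localizing to balls of radius $R^{-C}$ and rescaling them. The singularity of $\mathsf m$ at zero is removed by non-stationary phase. Each $\mathsf m_j$ preserves supports and the envelope.

Suppose $\bar u-u=O(\varepsilon)$ and the amplitudes are in $\mathcal W(R^C\varepsilon^{1/2})$. Then (4.7) differs from (4.5) by terms whose relative size and Lipschitz constant are at most $R^C$ times one of the following:

- $\varepsilon|\mathbf k|$, from the error in the eikonal equation, the $z$-dependence, and $\bar u-u$;
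- $1/|\mathbf k|$, from the operators $\mathsf m_j$ and from derivatives of the amplitudes;
- $\varepsilon^{1/2}$, from the quadratic term.

For the last item we use $\mathsf E^2\lesssim\mathsf E$, and the fact that each harmonic $w_\nu$ of $w$ satisfies $w_\nu\cdot\nabla\Phi\in\mathcal W(R^C\varepsilon^{1/2})$. This holds because its leading part is orthogonal to $\nabla\Phi$. Since $\frac25<a\le\frac12$, all three factors are at most $R^C\varepsilon^{2/5}$.

Start from the pulses of Step 4 and from one Picard iterate of (4.8). Suppose the residual of (4.7) is in $\mathcal W(\varepsilon^{1/2+N/4})$ and that of (4.8) is $O(\varepsilon^{1+N/4})$. Cancel the first by Step 3, keeping $N+2$ terms in the expansions. This changes the second residual by $O(\varepsilon^{1+N/4})$. Then cancel the second by integration in time. By Step 1 and the list above, we obtain the same bounds with $N+1$ in place of $N$. Each derivative in $s$ costs at most $R^C$ on the amplitudes.

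The corrections change $\bar u(t+\sigma)$ by $O(\varepsilon^{7/5})$. Together with Steps 1 and 4, this gives assertion 4 at every finite order $N$.

Finally, let $N=N(\tau)\to\infty$ so slowly that the following holds. In the estimates with $K=0$, all hidden factors for stages and derivatives of order at most $N(\tau)$ are bounded by $\varepsilon^{-1/100}$. Let $u^\sharp$ be the approximation of order $N(\tau)$. Assertions 1–3 follow. For assertion 4 with given $K$ and $\beta$, finitely many corrections are estimated in $\mathcal C^K$. The others are estimated in $\mathcal C^0$, using $\widetilde M^0_\beta\le\Lambda^K\widetilde M^K_\beta$. ∎

## 5. The feedback scheme

### 5.1. Definition of the scheme

We first define a smoothing operator $\Pi=\Pi_y\Pi_z$. The operator $\Pi_y$ is a smooth radial cutoff to frequencies $\tau^a|\xi|\le R\mu\Lambda$. Let $\mathsf k$ be a Schwartz function with integral one and vanishing higher moments, and let $\ell=\bar\rho^{\,d}/(\mu\Lambda)$. On $u_\theta$ and $u_z$ set

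$$\Pi_zf(z)=\int\mathsf k(s)f(z-\ell(z)s)\,ds.$$

On $u_r$ use the same formula with $\mathsf k(s)(1-\ell'(z)s)$ in place of $\mathsf k(s)$. Then $\Pi$ maps states to states and commutes with $e^{-sA}$.

The operator $\Pi$ is dominated by maximal functions, so it preserves the bounds used above. Further derivatives $\tau^a\nabla_y$ and $\bar\rho^{\,d}\partial_z$ can be put on the kernel, at a cost $R\mu\Lambda$ and $\mu\Lambda$ respectively. This gives

$$\frac{\|\partial^\beta\Pi G\|}{M^0_\beta}\le C_\beta\max_{|\beta'|\le1}\frac{\|\partial^{\beta'}G\|}{M^1_{\beta'}}.\tag{5.1}$$

By Taylor's formula, if $G\in\mathcal C^K(R^C)$ for every $K$, then $(1-\Pi)G$ is flat in every $H^k$.

Fix a small $\tau_0$ and let $t_0=-\tau_0$. Define the initial state by cutting off $\Omega_0(t_0)$ and the stream function $\int_0^rW_0(t_0)r\,dr$ at $r\sim1$. This state belongs to $C_c^\infty$. By (B1), the corresponding $v$ and its derivatives are $\lesssim R^C(\bar\rho^{\,b-a}+\bar\rho^{\,h})$ in the norm $X$, which is much smaller than $m_0$.

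Given a $0$-regular state $u_j$ at time $t_j$, apply Proposition 4.2 and set $t_{j+1}=t_j+\sigma_j$ and

$$u_{j+1}=e^{-\sigma_jA}u_j+\Pi\big(u_j^\sharp(t_{j+1})-e^{-\sigma_jA}u_j\big).\tag{5.2}$$

Subtract the equation for $U_0$. By assertion 4 of Proposition 4.2,

$$v_{j+1}=e^{-\sigma_jA}v_j+\sigma_j\Pi G_j+\sigma_j\mathcal R_j',\qquad G_j=\operatorname{Div}((1-\chi_*)T)+\mathcal R_j.\tag{5.3}$$

The term $\mathcal R_j'$ consists of the time discretization error for $U_0$ and of $(1-\Pi)(\partial_tU_0+AU_0)$. It belongs to $\mathcal C^K(\varepsilon^{1/4})$ for every $K$. The radial component of $v$ is driven only by $\mathcal R_j$.

### 5.2. Estimates for the error

In physical time, set $[\![G]\!]=\sup_{0\le s\le\tau}(s+\sigma)\|e^{-sA}G\|$.

**Lemma 5.1** (Gain outside the controlled region). *If $u_j$ is $K$-regular, then $[\![\partial^\beta G_j]\!]\lesssim R^{-\omega/2}m_0M_\beta^{K+1}$ for all $\beta$.*

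*Proof.* The remainder $\mathcal R_j$ and the range $s\le\sigma$ contribute at most $\varepsilon^{1/4}R^C\widetilde M^K_\beta$. It remains to bound $s|e^{-sA}F|_X$ in local units, for the three parts $F$ of $\operatorname{Div}((1-\chi_*)T)$ arising from

$$1-\chi_*=(1-\chi_f^2)+\chi_f^2(1-\chi_c^2)+\chi_f^2(1-\chi_e^2).$$

We write the estimates for $\beta=0$, with $m$ as in Lemma 4.1.

*Far along the axis.* Here $|F|_Y\lesssim1+m$ by (B1) and Lemma 4.1, and the local time satisfies $s\lesssim R^{-5}$. By (4.1), the contribution is $\lesssim R^{-5(1-a)}(1+m)\le R^{-5/2}(1+m)$.

*The core.* Here $F$ has mean zero and is supported in $r\le2/R$. It is bounded by the supremum of $|E_0+E'|$ on that ball, that is, by $R^{1-\iota}+m$. For such an $F$ with $|F|\le1$, the kernel bounds give

$$|e^{-sA}F|_X\lesssim\min\big((Rs^a)^{-1},\ (Rs^a)^{-3}\big).$$

The first bound uses the weight $\varrho$, and the second uses the vanishing mean. Since $1<2\gamma<3$, the contribution is $\lesssim R^{-2\gamma}(R^{1-\iota}+m)$.

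*The exterior.* The term $(1-\chi_e^2)E_0$ has $X$-norm $\lesssim R_1^{-1}$, by (B1). The term containing $(\chi_e^2)_rT$ has $X$-norm $\lesssim R_1^{-1}(1+m)$, by (B2) and Lemma 4.1. The term $(1-\chi_e^2)E'$ has $Y$-norm $\lesssim R^{-4/3}m$. We apply (4.1) to each.

Altogether we obtain $R^{-2-2\omega}+R^{-4/3}m$. The same argument applies to derivatives, each radial derivative of a cutoff costing at most $R$. It gives

$$R^{-2-2\omega}R^i+R^{-4/3}m_0M^K_{\beta+(0,1)}\le\big(R^{-\omega}+R^{-4/3}\mu\Lambda^2\big)\,m_0M^{K+1}_\beta.$$

Since $\mu=R\Lambda^2$ and $\omega\le\frac14$, the claim follows for small $\eta$. ∎

**Proposition 5.2** (Regularity of the states). *If $\tau_0$ is small, the scheme (5.2) is defined for all $j$, and the states are $K$-regular for every $K$, uniformly in $j$ and $\tau_0$.*

*Proof.* We first compare the norms at two times $t'<t$. In physical variables, each weight in $|\cdot|_X$ is a fixed positive power of $\bar\rho$ times a factor that does not increase in time, apart from the growth of $R_1$. The powers are at least $b-a>0$. Also $\bar\rho(t)/\bar\rho(t')\le C\min(1,R^5\tau/\tau')$. The factors $R_1$ and $1/m_0$ grow by at most $(\tau'/\tau)^{C\delta}$, while the weights $M_\beta^K$ increase. Hence, for a fixed function $f$, the quantity $\|\partial^\beta f\|/(m_0M^K_\beta)$ increases from $t'$ to $t$ by at most a factor $CR^{C\delta}\le C\Lambda$.

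Iterate (5.3) and use $\sum_{j<J}\sigma_j/(t_J-t_j)\le C\log(1/\tau_J)$. The initial state and the terms $\mathcal R'_j$ contribute less than any fixed negative power of $R$ that we need. We obtain

$$\frac{\|\partial^\beta v_J\|}{m_0M^K_\beta}\lesssim\Lambda\sup_{j<J}\frac{[\![\partial^\beta\Pi G_j]\!]}{m_0M^K_\beta}+1,\tag{5.4}$$

where each quotient is evaluated at its own time. The same comparison shows that a factor $R^{-\omega/4}$ under the supremum absorbs $\Lambda$ and the logarithm.

Suppose that $[\![\partial^\beta G_j]\!]\le R^{-\omega/4}m_0M^1_\beta$ for all $|\beta|\le1$ and $j<J$. By (5.1) and (5.4), $u_J$ is $0$-regular, with bounds independent of $J$ and $\tau_0$. So Proposition 4.2 applies to $u_J$. By Lemma 5.1, the assumed bound also holds for $j=J$ if $\tau_0$ is small. Thus the scheme never stops, and all states are $0$-regular.

If all states are $K$-regular, Lemma 5.1 and (5.4) show that they are $(K+1)$-regular. The claim follows by induction on $K$. ∎

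### 5.3. Proof of Theorem 2.1

*Step 1: The force.* Since $\sigma_j=\tau_j^{1+h-C_1\delta}$, we have $t_j\uparrow0$. By Propositions 4.2 and 5.2, the field to which $\Pi$ is applied in (5.2) belongs to $\mathcal C^K(R^C)$ for every $K$. Therefore $u_{j+1}-u_j^\sharp(t_{j+1})$ is flat in every $H^k$.

On $[t_{j+1},t_{j+1}+\tau_j^2]$, both $u_j^\sharp$ and $u_{j+1}^\sharp$ solve the equations up to flat errors, and their gradients are $O(\tau_j^{-2})$. By the energy estimate, their difference is flat in $L^2$ on this interval. Interpolation with assertion 2 of Proposition 4.2 shows that all its space-time derivatives are flat too.

Glue the two fields by a cutoff in time on this interval. This yields $u\in C^\infty([t_0,0);H^\infty)$ for which

$$f=\partial_tu+\mathbb P\operatorname{div}(u\otimes u)+(-\Delta)^\gamma u$$

has all derivatives flat in $L^2$, uniformly in $\tau_0$. Extend $f$ by zero to $t\ge0$. It is smooth, and $\|f\|_{C^k_tH^k}\le\varepsilon_0$ if $\tau_0$ is small. A translation in time gives the statement with $T_*=\tau_0$.

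*Step 2: The initial energy.* By (B3), the swirl and axial parts of $U_0(t_0)$ have energy at most $1+o(1)$ as $\tau_0,z_0\to0$. By (B1), the radial velocity of the initial state and the effect of the cutoff at $r\sim1$ contribute at most

$$\int_{|z|\le z_0}\rho^{4a-2}\,dz,$$

with a factor subpolynomial in $\rho$ in the integrand. This tends to zero with $z_0$, because $4a-2+d=2h>0$. So $\frac12\|u_0\|_{L^2}^2\le1+\varepsilon_0$ if we choose first $z_0$ and then $\tau_0$ small.

*Step 3: Concentration.* At time $t_j$, the field $u$ equals $u_j$ up to a flat error. Note that $2(b-a)=d$. On the set given by (B3), the squared $L^2$-norm of the error $v_j$ is therefore

$$\lesssim\Lambda^2m_0^2\,\tau_j^{-2(b-a)}\,\tau_j^d=\Lambda^2m_0^2,$$

which tends to zero. That set is contained in $\{|x|\le\tau_j^{1/4}\}$ for large $j$, since $a>d\ge\frac13$. So assertion 1 follows from (B3).

*Step 4: The defect.* By weak–strong uniqueness, every Leray–Hopf solution agrees with $u$ before $T_*$. Its value at $T_*$ is the weak limit of $u(t_j)$. For each $r_0>0$, weak lower semicontinuity on $\{|x|>r_0\}$ and assertion 1 give

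$$\tfrac12\|u(T_*)\|_{L^2(|x|>r_0)}^2+1\le\lim_{t\uparrow T_*}\tfrac12\|u(t)\|_{L^2}^2.$$

The limit exists because (1.2) holds for $t<T_*$. Letting $r_0\to0$ and using (1.2) gives the first inequality in assertion 2. The second follows from Step 2, since the work of the force is at most $T_*\varepsilon_0\sup_t\|u(t)\|_{L^2}\le\varepsilon_0$. ∎
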